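\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\gep}{\varepsilon}
\newcommand{\gl}{\lambda_N}
\newcommand{\lint}{\llbracket}
\newcommand{\rint}{\rrbracket}

\begin{document}

\title[Cutoff for lozenge tilings]{Cutoff for lozenge tilings and for the adjacent walk in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Stacking copies of the adjacent walk on the simplex and forcing them to interlace gives a Gibbs sampler for a two-dimensional surface with hard constraints. Its lattice counterparts are the heat-bath dynamics on lozenge tilings and the tower dynamics of Luby, Randall and Sinclair, whose mixing time Wilson located up to a constant factor. We prove that on a cylinder of size $N$, with flat boundary conditions of any non-degenerate slope, all three chains have a total variation cutoff at time $\frac{2}{\pi^2}N^2\log N$, with a window $O(N^2\log\log N)$. The upper bound on the mixing time and the bound on the window hold in every domain with flat boundary conditions.

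\medskip\noindent
{\bf MSC 2020 subject classifications}: Primary 60J27; Secondary 60J25, 82C22.\\
{\bf Keywords}: {\it Mixing time; Cutoff; Lozenge tilings; Interlacing; Gibbs sampler.}
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Local Markov chains are a standard tool for sampling from a high-dimensional convex body, or from the lattice points in it. For convex bodies, polynomial bounds on the mixing time hold in great generality; see \cite{KV26} for the Gibbs sampler. Sharp asymptotics are much rarer. Caputo, Labb\'e and Lacoin \cite{CLL20} obtained them for the adjacent walk on the simplex, in which $N-1$ ordered points are resampled one at a time between their neighbours: this chain has a cutoff at time $\pi^{-2}N^2\log N$. Like its lattice analogue \cite{Lac16}, it describes a one-dimensional interface.

For two-dimensional surfaces with hard constraints the question goes back to Wilson \cite{Wil04}. He studied the chain on lozenge tilings introduced by Luby, Randall and Sinclair \cite{LRS01}, and found its mixing time in the hexagon up to a constant factor. To our knowledge that factor has not been removed in any geometry, and cutoff has not been proved for a local dynamics on two-dimensional tilings.

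We prove cutoff for this chain on a cylinder, and we identify the constant. The same proof covers the heat-bath dynamics on tilings and its continuous version, which is the two-dimensional form of the adjacent walk.

\subsection{Model and results}
Fix $\kappa\in(0,1)$. The parameters of the model are two integers $N,n$ and two reals $\alpha,\ell$. They may vary with $N$, provided that, with $\beta:=\ell/n$,
\begin{equation}\label{eq:param}
\kappa N\le n\le N/\kappa,\qquad \alpha\ge\kappa,\qquad \beta-\alpha\ge\kappa,\qquad \beta\le 1/\kappa .
\end{equation}
Let $\X$ be $\R$ or $\Z$; in the second case $\ell$ is an integer. An \emph{interlacing array} is a map $x:\lint0,N\rint\times\Z\to\X$ such that
\begin{equation}\label{eq:interlace}
x(k,i)\le x(k+1,i)\le x(k,i+1),\qquad x(k,i+n)=x(k,i)+\ell .
\end{equation}
We identify the sites $(k,i)$ and $(k,i+n)$, so that the difference of two arrays is a function on a cylinder. The set of its interior sites is $\cC:=\lint1,N-1\rint\times\Z/n\Z$.

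The reference plane is $p(k,i):=\alpha k+\beta i$. If $\X=\R$ we set $p_*=p$. If $\X=\Z$, then $p_*$ is any interlacing array with $|p_*-p|\le1/\kappa$, for instance $\lfloor p\rfloor$. The state space $\Omega$ consists of the interlacing arrays that agree with $p_*$ on the columns $k=0$ and $k=N$, and $\pi$ is the uniform measure on $\Omega$.

For $\X=\R$, the set $\Omega$ is a polytope and $\pi$ is a finite version of the bead model \cite{Bou09}. For $\X=\Z$, the points $(k,x(k,i)+i+k/2)$ are the centres of the horizontal lozenges in a tiling of a cylinder. The three types of lozenges appear in proportions $1:\alpha:\beta-\alpha$, so every non-degenerate slope is allowed.

A site $v=(k,i)\in\cC$ has two \emph{lower neighbours} $(k-1,i)$, $(k+1,i-1)$ and two \emph{upper neighbours} $(k+1,i)$, $(k-1,i+1)$. Given the other coordinates, $x(v)$ is free to move in $[a_x(v),b_x(v)]$, where $a_x(v)$ is the maximum of $x$ over the lower neighbours and $b_x(v)$ is its minimum over the upper ones. We set $g_x(v):=b_x(v)-a_x(v)$. We consider the following continuous time chains, all reversible with respect to $\pi$.
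\begin{itemize}
\item \emph{Heat-bath dynamics}, for $\X=\R$ or $\X=\Z$. At rate one, each $x(v)$ is replaced by a uniform point of $[a_x(v),b_x(v)]\cap\X$.
\item \emph{Tower dynamics}, for $\X=\Z$. Each $x(v)$ jumps to each integer $z\ne x(v)$ of $[a_x(v),b_x(v)]$ at rate $1/(2|z-x(v)|)$.
\end{itemize}
The tower dynamics is the chain of \cite{LRS01,Wil04} in particle coordinates; see also \cite{LT18}. If the second inequality in \eqref{eq:interlace} is dropped, each row $k\mapsto x(k,i)$ of the real heat-bath dynamics is an independent adjacent walk.

All statements below apply to each of the three chains. We write $X^x_t$ for the chain started at $x$, $P_t^x$ for its law and $\cL$ for the generator. We set $\gl:=1-\cos(\pi/N)$.

\begin{proposition}\label{prop:gap}
The spectral gap equals $\gl$. An associated eigenfunction is $\Phi-\pi(\Phi)$, where
\[
\Phi(x):=\sum_{(k,i)\in\cC}\sin\Big(\frac{\pi k}{N}\Big)(x-p)(k,i).
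\]
\end{proposition}

This proposition follows Wilson's computation. Our subject is the mixing time, defined for $\gep\in(0,1)$ by
\[
T_N(\gep):=\inf\{t\ge0: d_N(t)<\gep\},\qquad d_N(t):=\sup_{x\in\Omega}\|P^x_t-\pi\|_{TV}.
\]

\begin{theorem}\label{th:main}
There are constants $C=C(\kappa)$ and $C_\gep=C_\gep(\kappa)$ such that, for every $\gep\in(0,1)$ and all large $N$,
\[
\frac{\log N}{\gl}-C_\gep N^2\le T_N(\gep)\le\frac{\log N}{\gl}+CN^2\log\log N .
\]
In particular there is cutoff, and
\[
\lim_{N\to\infty}\frac{T_N(\gep)}{N^2\log N}=\frac{2}{\pi^2}.
\]
\end{theorem}

Wilson's coupling argument gives the upper bound $(3+o(1))\gl^{-1}\log N$ for the lattice chains. Theorem \ref{th:main} says that the cutoff time is $(2\gl)^{-1}$ times the logarithm of the number of particles, exactly as in \cite{CLL20}, whatever the slope.

\subsection{Generalization to arbitrary domains}
Let $D$ be any subset of $\cC$. We now update only the sites of $D$, and $\Omega$ is the set of interlacing arrays that agree with $p_*$ off $D$. The notation $\pi$, $d_N$, $T_N$ refers to this chain. The set $D$ may be a planar region of diameter $O(N)$, which gives the planar boundary conditions of \cite{CMT12}.

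The set $\Omega$ has a maximal element $\wedge$ and a minimal element $\vee$. We define
\begin{gather*}
\vol(x):=\sum_{v\in\cC}(x-p)(v),\qquad m(t):=\E\,\vol(X^\wedge_t)-\E\,\vol(X^\vee_t),\\
t_D:=\inf\{t\ge0:m(t)\le N^2\}.
\end{gather*}
So $t_D$ is the time at which the extremal surfaces come within an average distance of order one.

\begin{theorem}\label{th:domain}
There are constants $C,C_\gep$ as above such that, for every $\gep\in(0,1)$, all large $N$ and every $D\subset\cC$,
\[
t_D-C_\gep N^2\le T_N(\gep)\le t_D+CN^2\log\log N .
\]
Moreover $t_D\le\gl^{-1}\log N+CN^2$, and $t_\cC\ge\gl^{-1}\log N-CN^2$.
\end{theorem}

Theorem \ref{th:main} is the case $D=\cC$.

\begin{remark}
Theorem \ref{th:domain} gives cutoff for every sequence of domains whose mixing time is much larger than $N^2\log\log N$. We expect this to hold for all macroscopic domains, but we prove it only for the full cylinder. The hexagon is not covered, because our argument uses the absence of frozen regions.
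\end{remark}

\subsection{Comments on the proof and related work}
Cutoff for one-dimensional interfaces is established in \cite{Lac16,CLL20,CLL22}. In higher dimensions it is known for the Gaussian free field \cite{GG23} and for the exclusion process \cite{Che26,HKS26}, whose equilibrium measures are Gaussian or conditioned product measures. For lozenge tilings, the works \cite{CMT12,LT15} give diffusive bounds for the single-flip dynamics up to subpolynomial factors, and \cite{LT18} proves a hydrodynamic limit for the two lattice chains above.

As observed in \cite{LRS01,Wil04}, the volume $V$ between two coupled surfaces is a supermartingale whose mean is controlled by the one-dimensional heat equation. The lower bound uses Wilson's method, with a quadratic identity that controls the variance from any initial state.

For the upper bound we borrow an idea from \cite{Lac16,CLL20}: when the mean of $V$ has become small, its own fluctuations drive it to zero. The size of these fluctuations is governed by the area on which the surfaces differ. If they differ by a height $H$, this area is about $V/H$ and extinction takes a time about $VH$. Slightly after $t_D$ we know that $V\ll N^2$, but the heat equation only sees column sums and allows $H$ to be a power of $N$. In \cite{CLL20} the required a priori control comes from censoring and the FKG inequality, applied to a bounded number of marked particles which cut the system into small pieces. In two dimensions one would have to mark order $N$ particles, and that argument breaks down.

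The new ingredient is a way to reduce $H$ one thin layer at a time. We couple the chain with a vertical translate $Y+h$ of the stationary process. The part of the surface above $Y+h$ has area at most about $V/h$, so fluctuations erase it in a time about $V/h$, provided that it is thin. Once it is erased, monotonicity and the rigidity of $Y$ keep the surface below the corresponding ceiling under \emph{any} later coupling. The next layer is therefore thin as well, and we may lower $h$ and start again. The total time is $\sum_h V/h$ up to logarithmic factors, and this is less than $N^2$. Neither censoring nor correlation inequalities are needed.

\section{Preliminaries}

From now on $D\subset\cC$ is arbitrary and $N$ is large. The positive constants $c,C$ depend only on $\kappa$, and all $o(1)$ terms are uniform in $D$ and in the initial state. By \eqref{eq:interlace}, $|x-p|\le CN$ for all $x\in\Omega$.

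\subsection{Monotone coupling}\label{sec:coupling}
Consider two interlacing arrays $x,y$, each evolving in $D$ with its own frozen values off $D$. Assume that $x\le y$ off $D$; no order is assumed in $D$. We define the \emph{excess} $e$, its volume $V$, and the quantity $\bar e$ by
\begin{gather*}
e(v):=(x(v)-y(v))_+,\qquad V:=\sum_{v\in D}e(v),\\
\bar e(v):=\tfrac12\big(a_x(v)-a_y(v)\big)_++\tfrac12\big(b_x(v)-b_y(v)\big)_+ .
\end{gather*}
We construct a Markovian coupling, and for each $v\in D$ a finite measure $q_v$ depending on $(x,y)$, with the following property. Transitions at $v$ carry a label $\Delta\ge-e(v)$, they occur with intensity $q_v(d\Delta)$, the new value of $e(v)$ is at most $e(v)+\Delta$, and
\begin{equation}\label{eq:drift}
\int\Delta\,q_v(d\Delta)\le\bar e(v)-e(v).
\end{equation}
We drop the argument $v$ during the construction.

\smallskip\noindent\emph{Heat-bath dynamics.} Both arrays use the same clocks. When the clock at $v$ rings, draw $\eta$ uniformly in $[a_y,b_y]\cap\X$ and $\tilde\xi$ uniformly in $[a_x\vee a_y,b_x\vee b_y]\cap\X$. Make them equal with the largest possible probability, and independent conditionally on being different. The endpoints of the second interval dominate those of the first. Hence the unshared part of the law of $\eta$ lies to the left of the unshared part of the law of $\tilde\xi$, and $\tilde\xi\ge\eta$.

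Next draw $\xi\le\tilde\xi$, uniform in $[a_x,b_x]\cap\X$, by the quantile coupling. The new values are $\xi$ for $x$ and $\eta$ for $y$. We set
\[
e^+:=\tilde\xi-\eta,\qquad\Delta:=e^+-e .
\]
Since $\E e^+=\bar e$, \eqref{eq:drift} holds. When $\X=\R$ and $g_y>0$, the overlap of the two uniform laws is at least $(g_y-(a_x-a_y)_+)/(g_y+(b_x-b_y)_+)$. Therefore
\begin{equation}\label{eq:fail}
\P(e^+>0)\le2\bar e/g_y .
\end{equation}

\smallskip\noindent\emph{Tower dynamics.} For each site, each target $z\in\Z$ and each direction, proposals arrive at rate $1/2$, with a uniform mark $U\in[0,1]$. An upward proposal moves $x$ to $z$ if $x<z\le b_x$ and $U\le1/(z-x)$. Downward proposals act symmetrically. Both arrays use the same proposals, and $\Delta$ is the increment of $e$. We claim that upward proposals contribute at most $\frac12[(b_x-b_y)_+-e]$ to \eqref{eq:drift}.

Suppose that $x\le y$. If $y<z\le b_y$, then $y$ accepts whenever $x$ does. So excess is created only by targets $z\in(b_y,b_x]$, and each of them contributes $(z-y)/(2(z-x))\le1/2$.

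Suppose that $x>y$. Upward proposals give $x-y$ the drift $\frac12[b_x-b_y-e]$. For the same reason as before, $x-y$ becomes negative only through targets $z\in(b_x,b_y]$, and taking the positive part adds at most $1/2$ for each of them.

This proves the claim. By symmetry, downward proposals contribute at most $\frac12[(a_x-a_y)_+-e]$, and \eqref{eq:drift} follows.

\begin{lemma}\label{lem:coupling}
The coupling preserves each of the relations $x\le y$ and $x\ge y$. One has $\sum_{v\in D}\bar e(v)\le V$, the process $V_t$ is a supermartingale, and $\E V_t\le Ce^{-\gl t}V_0$.
\end{lemma}

\begin{proof}
The first assertion is clear from the construction. For the others, note that
\begin{equation}\label{eq:minmax}
\big(b_x(k,i),\,a_x(k,i+1)\big)=\big(A\wedge B,\,A\vee B\big),
\end{equation}
where $A=x(k-1,i+1)$ and $B=x(k+1,i)$. For any reals $A,B,A',B'$,
\[
(A\wedge B-A'\wedge B')_++(A\vee B-A'\vee B')_+\le(A-A')_++(B-B')_+ .
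\]
Write $V^{(k)}=\sum_ie(k,i)$, so that $V^{(0)}=V^{(N)}=0$. We obtain
\[
\sum_i\bar e(k,i)\le\tfrac12\big(V^{(k-1)}+V^{(k+1)}\big).
\]
Summing over $k$ gives $\sum\bar e\le V$, and then \eqref{eq:drift} shows that $V_t$ is a supermartingale. Also $k\mapsto\E V^{(k)}_t$ is a subsolution of the heat equation for the rate one simple random walk killed at $0$ and $N$. This walk survives up to time $t$ with probability at most $Ce^{-\gl t}$, from any starting point.
\end{proof}

Reversing all inequalities gives a \emph{mirror coupling}, which controls $(y-x)_+$ when $x\ge y$ off $D$. Each statement below has a mirror version with the same proof.

By Lemma \ref{lem:coupling}, the function $m$ is non-increasing, and
\begin{equation}\label{eq:m}
m(t+s)\le Ce^{-\gl s}m(t),\qquad m(0)\le CN^3 .
\end{equation}
This proves the upper bound on $t_D$ in Theorem \ref{th:domain}. Both $P^x_t$ and $\pi$ lie stochastically between $P_t^\vee$ and $P^\wedge_t$. Gluing two monotone couplings with $X_t^\wedge$, we can therefore couple $X^x_t$ with some $Y\sim\pi$ so that
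\begin{equation}\label{eq:init}
\E\sum_{v\in D}\big(X^x_t(v)-Y(v)\big)_+\le m(t),\qquad\big|\E\,\vol(X^x_t)-\pi(\vol)\big|\le m(t).
\end{equation}

\subsection{Identification of the spectral gap}
Let $f$ be $1$-Lipschitz for the $\ell^1$ norm. Comparing both $x$ and $y$ with $x\vee y$ gives
\begin{equation}\label{eq:lip}
|e^{t\cL}f(x)-e^{t\cL}f(y)|\le Ce^{-\gl t}\|x-y\|_1 .
\end{equation}
Lipschitz functions are dense in $L^2(\pi)$, so the spectral theorem shows that the gap is at least $\gl$, as in \cite{CW97}.

Now take $D=\cC$. For all three chains, the drift of $x(v)$ is $\frac12(a_x(v)+b_x(v))-x(v)$. By \eqref{eq:minmax}, the column sums $S_k=\sum_{i=1}^nx(k,i)$ satisfy
\[
\cL S_k=\tfrac12(S_{k-1}+S_{k+1})-S_k .
\]
Hence $\cL\Phi+\gl\Phi$ is constant, which proves Proposition \ref{prop:gap}.

By \eqref{eq:param}, the maximum of $p_*$ and $p-1/\kappa+\kappa\min(k,N-k)$ belongs to $\Omega$; when $\X=\Z$ the second array is rounded down. Thus $\Phi(\wedge)-\Phi(\vee)\ge cN^3$, and
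\[
m(t)\ge\E\Phi(X_t^\wedge)-\E\Phi(X_t^\vee)\ge cN^3e^{-\gl t}.
\]
This proves the lower bound on $t_\cC$ in Theorem \ref{th:domain}.

\subsection{Equilibrium estimates}
Set
\[
R:=\lceil(\log N)^3\rceil,\qquad\cR:=\{x:|x-p|\le R\text{ at every site}\}.
\]
The next statement is in the spirit of the fluctuation bounds of \cite{CMT12}. It is proved in Appendix \ref{app}.

\begin{proposition}\label{prop:rigid}
We have $\pi(\cR^c)\le e^{-c(\log N)^2}$.
\end{proposition}

In the continuous case we also need to know that resampling intervals are rarely short.

\begin{lemma}\label{lem:small}
If $\X=\R$, then $\pi(g_x(v)<\gamma)\le CR^2\gamma+\pi(\cR^c)$ for all $v\in D$ and $\gamma>0$.
\end{lemma}

\begin{proof}
Let $f(w)=\kappa(\mathrm{dist}(w,v)-1)_+$, where $\mathrm{dist}$ is the graph distance for the neighbour relation. The arrays $p\pm f$ are interlacing. Let $B=\{w\in D:f(w)<R\}$, so that $|B|\le CR^2$.

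Given the values off $B$, the array is uniform on a polytope $K\subset\R^B$. Suppose that $K$ contains some $x'\in\cR$. Then $z=(x'\wedge(p+f))\vee(p-f)$ belongs to $K$. It equals $p$ on the neighbours of $v$, so $g_z(v)\ge2\kappa$. The map $x\mapsto g_x(v)$ is concave and non-negative on $K$. It is therefore at least $2\kappa s$ on $(1-s)K+sz$, for $s\in[0,1]$. This set has relative volume $(1-s)^{|B|}\ge1-s|B|$.
\end{proof}

The total jump rate is at most $CN^2\log N$. By reversibility, the stationary process $Y$ thus satisfies
\begin{equation}\label{eq:exit}
\P\big(Y_t\in A\text{ for some }t\le5N^2\big)\le N^5\pi(A)
\end{equation}
for every measurable set $A$.

\section{Lower bound on total variation distance}

We use the volume as a distinguishing statistic. The following bound holds uniformly in time and in the initial state.

\begin{lemma}\label{lem:var}
For all $x\in\Omega$ and $t\ge0$, $\Var[\vol(X^x_t)]\le CN^4$. The same bound holds under $\pi$.
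\end{lemma}

\begin{proof}[Proof of the lower bound in Theorem \ref{th:domain}]
Let $K\ge1$. If $0\le t\le t_D-\gl^{-1}\log(CK)$, then \eqref{eq:m} gives $m(t)\ge KN^2$. So one of the two extremal chains has a mean volume at distance at least $KN^2/2$ from $\pi(\vol)$. By Lemma \ref{lem:var} and Chebyshev's inequality, $d_N(t)\ge1-CK^{-2}$. It remains to choose $K$ large in terms of $\gep$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:var}]
The variance is the expected bracket of the martingale $s\mapsto(e^{(t-s)\cL}\vol)(X^x_s)$. For each of the three chains, the squared jumps of $x(v)$, integrated against their rates, add up to at most $g_x(v)^2$. By \eqref{eq:lip},
\[
\Var[\vol(X^x_t)]\le C\int_0^te^{-2\gl(t-s)}\,\E\sum_{v\in D}g_{X^x_s}(v)^2\,ds .
\]
It is therefore enough to prove that
\begin{equation}\label{eq:gsq}
\E\int_s^{s+N^2}\sum_{v\in D}g_{X^x_{s'}}(v)^2\,ds'\le CN^4\qquad\text{for all }s\ge0 .
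\end{equation}
The bound under $\pi$ then follows by letting $t\to\infty$.

Let $u=x-p$, and for $v\in\cC$ set
\[
\Theta(v):=\tfrac12(a_x(v)-p(v))^2+\tfrac12(b_x(v)-p(v))^2-u(v)^2 .
\]
Take $v\in D$ and write $g=g_x(v)$. A direct computation shows that $\Theta(v)-\cL[u(v)^2]$ equals
\[
\frac{g^2}6,\qquad\frac{g(g-1)}6,\qquad\frac{(b_x(v)-x(v))^2+(x(v)-a_x(v))^2-g}4
\]
for the real heat-bath, integer heat-bath and tower dynamics respectively. Each of these is at least $g^2/16-1$. For $v\in\cC\setminus D$ we have $\Theta(v)\ge-C$. Hence
\[
\cL\sum_{v\in\cC}u(v)^2\le\sum_{v\in\cC}\Theta(v)-\frac1{16}\sum_{v\in D}g_x(v)^2+CN^2 .
\]
To bound the first sum on the right, let $\delta=\beta/2-\alpha$. By \eqref{eq:minmax},
\begin{multline*}
\big(b_x(k,i)-p(k,i)\big)^2+\big(a_x(k,i+1)-p(k,i+1)\big)^2\\
=\big(u(k-1,i+1)+\delta\big)^2+\big(u(k+1,i)-\delta\big)^2+\frac{\beta^2}2-\beta|A-B| .
\end{multline*}
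Drop the last term and sum over $(k,i)\in\cC$. The terms linear in $u$ telescope to the columns $0,1,N-1,N$, and contribute $O(N^2)$. The quadratic terms add up to at most $2\sum_\cC u^2+CN$. Thus $\sum_\cC\Theta\le CN^2$. Since $0\le\sum_\cC u^2\le CN^4$, Dynkin's formula gives \eqref{eq:gsq}.
\end{proof}

\section{Upper bound on total variation distance}

\subsection{Decomposition of the proof}
By \eqref{eq:m}, there is a time $t_1\le t_D+CN^2\log\log N$ such that
\begin{equation}\label{eq:t1}
m(t_1)\le N^2R^{-40}.
\end{equation}
We first upgrade this bound on the average distance to a uniform one.

\begin{proposition}\label{prop:flat}
For every $x\in\Omega$, with probability $1-o(1)$,
\[
|X^x_t-p|\le6R\qquad\text{at every site, for all }t\in[t_1+N^2,\,t_1+5N^2].
\]
\end{proposition}

With this estimate the chain can be merged with the stationary process.

\begin{proposition}\label{prop:merge}
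We have $d_N(t_1+5N^2)=o(1)$.
\end{proposition}

Proposition \ref{prop:merge} is the remaining part of Theorem \ref{th:domain}. Both propositions rest on the estimates of the next subsection. In their proofs we write $X_t$ for $X^x_{t_1+t}$ and set
\[
V_*:=N^2R^{-39}.
\]

\subsection{The decay rate of the excess}
We work in the setting of Section \ref{sec:coupling}. Let $c_0>0$ be such that
\[
\sqrt{1+z}\le1+z/2-c_0\min(z^2,|z|)\qquad\text{for all }z\ge-1 .
\]
For a pair $(x,y)$ with $V>0$, define
\[
\Gamma_v:=\int\min(\Delta^2,|\Delta|V)\,q_v(d\Delta),\qquad\Gamma:=\sum_{v\in D}\Gamma_v,
\]
and
\[
r:=\min\Big\{1,\ \frac{V-\sum_{v\in D}\bar e(v)}{2V}+\frac{c_0\Gamma}{V^2}\Big\}.
\]
Both terms of the last sum are non-negative. We set $r=1$ on the absorbing set $\{V=0\}$.

\begin{lemma}\label{lem:extinct}
If $V_0\le N^4$, then for every $t\ge0$,
\[
\P\Big(\int_0^tr_s\,ds\ge(\log N)^2\ \text{ and }\ V_t>N^{-100}\Big)\le N^{-100}.
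\]
\end{lemma}

\begin{proof}
By \eqref{eq:drift} and the choice of $c_0$, the generator of the coupling applied to $\sqrt V$ is at most $-r\sqrt V$. Hence $\sqrt{V_t}\exp(\int_0^tr_s\,ds)$ is a supermartingale. By Markov's inequality, the probability is at most $N^{52}e^{-(\log N)^2}$.
\end{proof}

The next lemma bounds $r$ from below. The only regularity that it asks of $x$ is a bound on the height of the excess.

\begin{lemma}\label{lem:rate}
Assume that $y-h\in\cR$ for some constant $h$, that $e\le7R$ at every site, and that $V>0$.
\begin{enumerate}
\item[(i)] We have $r\ge cR^{-6}/\#\{v:e(v)>0\}$.
\item[(ii)] Let $\gamma\in(0,1)$. Set $n_\gamma=\#\{v\in D:g_y(v)<\gamma\}$ if $\X=\R$, and $n_\gamma=0$ if $\X=\Z$. Then
\[
r\ge\frac{cR^{-6}}{1+n_\gamma+V/\gamma}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: a site with excess and room to move produces noise.} Let $0<\theta\le1/2$. Let $w\in D$ satisfy $e(w)\ge\theta$ and $b_y(w)-y(w)\ge\theta$. We claim that
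\begin{equation}\label{eq:site}
\Gamma_w\ge c\,\theta^2 .
\end{equation}
Since $V\ge\theta$, it suffices to show that $q_w(|\Delta|\ge\theta/8)\ge1/4$.

For the tower dynamics, the upward proposal with target $y(w)+1$ moves $y$ and does not move $x$. So $\Delta=-1$ at rate at least $1/2$.

For the heat-bath dynamics, $\Delta=-e(w)$ when $\tilde\xi=\eta$. We may thus assume that this event has probability less than $1/4$. Conditionally on its complement, $\eta$ is independent of $\tilde\xi$, and its law is at most $4/3$ times the uniform law on $[a_y(w),b_y(w)]\cap\X$. Since $g_y(w)\ge\theta$, this uniform law gives mass at most $1/2$ to any interval of length $\theta/4$, both for $\X=\R$ and for $\X=\Z$. Hence $|\Delta|\ge\theta/8$ with probability at least $\frac34\cdot\frac13$.

\smallskip\noindent
\emph{Step 2: every site with excess is close to such a site.} Let $L=\lceil(2R+2)/\kappa\rceil$. Given $v$ with $e(v)>0$, set $\theta=\min(e(v),1)/(2L)$ and build a path from $v$ as follows. As long as the current site $w$ satisfies $b_y(w)-y(w)<\theta$, move to an upper neighbour $w'$ with $y(w')=b_y(w)$.

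Since $x(w')\ge x(w)$, each step lowers $e$ by less than $\theta$. During the first $L$ steps we thus have $e\ge e(v)/2$, and in particular the path stays in $D$. In $L$ steps, $p$ would increase by at least $\kappa L\ge2R+2$ and $y$ by at most $1/2$. This contradicts $y-h\in\cR$. So the path stops earlier, at a site to which \eqref{eq:site} applies.

Each site is reached in this way from at most $CL^2$ sites $v$. Therefore $\Gamma\ge cR^{-4}\sum_v\min(e(v),1)^2$. Using $e\le7R$ and the Cauchy--Schwarz inequality, we get
\begin{equation}\label{eq:set}
\Gamma\ge\frac{cR^{-6}}{|B|}\Big(\sum_{v\in B}e(v)\Big)^2\qquad\text{for every non-empty set of sites }B .
\end{equation}
Taking $B=\{e>0\}$ proves (i). It also proves (ii) for $\X=\Z$, since then $|B|\le V$.

\smallskip\noindent
\emph{Step 3: proof of (ii) for $\X=\R$.} We may assume that $\sum_D\bar e\ge V/2$, since otherwise $r\ge1/4$. Call $v\in D$ \emph{bad} if $g_y(v)<\gamma$ or $e(v)>\gamma/8$, and \emph{good} otherwise. There are at most $n_\gamma+8V/\gamma$ bad sites.

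Suppose first that the sum of $\bar e$ over bad sites is at least $V/4$. Note that $\bar e(v)$ is at most half the sum of $e$ over the four neighbours of $v$. So the set $B$ of neighbours of bad sites satisfies $\sum_Be\ge V/8$, and \eqref{eq:set} gives the result.

Otherwise the sum of $\bar e$ over good sites is at least $V/4$. At a good site, \eqref{eq:fail} gives
\[
\E\big[e^+;\,e^+>\gamma/4\big]\ge\bar e(v)-\frac\gamma4\cdot\frac{2\bar e(v)}\gamma=\frac{\bar e(v)}2 .
\]
On the event $\{e^+>\gamma/4\}$ we have $\Delta\ge e^+/2\ge\gamma/8$. Hence $\Gamma_v\ge c\,\bar e(v)\min(\gamma,V)$. Summing over good sites yields $\Gamma/V^2\ge c\min(\gamma/V,1)$, which is enough.
\end{proof}

\subsection{Removing the excess layer by layer}

\begin{proof}[Proof of Proposition \ref{prop:flat}]
We prove the upper bound on $X_t-p$; the lower bound is its mirror version. Let $Y$ denote a stationary process, and consider the events
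\begin{align*}
G&:=\Big\{\sum_{v\in D}\big(X_t(v)-p(v)-R\big)_+\le V_*\ \text{ for all }t\le5N^2\Big\},\\
G'&:=\big\{Y_t\in\cR\ \text{ for all }t\le5N^2\big\}.
\end{align*}
By Proposition \ref{prop:rigid} and \eqref{eq:exit}, $\P(G')\ge1-N^{-100}$.

Couple $X_0$ and $Y_0$ as in \eqref{eq:init} and run the coupling of Section \ref{sec:coupling}. By \eqref{eq:t1} and the maximal inequality for non-negative supermartingales, $\sup_tV_t\le V_*$ with probability at least $1-1/R$. Together with $G'$, this implies $G$. So $\P(G)=1-o(1)$. The event $G$ involves $X$ alone, and hence this estimate is valid under any coupling.

We now introduce a second coupling. Let $J=\lceil CN/R\rceil$, with $C$ so large that $x\le y+JR$ for all $x,y\in\Omega$. Define
\[
s_J:=0,\qquad s_j:=s_{j+1}+\frac{C_1R^5V_*(\log N)^2}{j}\qquad(j=J-1,\dots,4),
\]
where $C_1$ is a large constant. Then $s_4\le CR^5V_*(\log N)^3\le N^2$. During $[s_{j+1},s_j]$ we apply the coupling of Section \ref{sec:coupling} to the pair $(X,\,Y+jR)$. After time $s_4$ the processes evolve independently. Each of $X$ and $Y$ is a Markov chain with its usual generator in the joint filtration. Set
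\begin{align*}
E_j&:=\{X_{s_j}\le Y_{s_j}+jR+1\},\\
F_j&:=\{X_t\le p+(j+1)R+1\ \text{ for all }t\in[s_j,5N^2]\}.
\end{align*}
The event $E_J$ always holds. We prove that $E_j$ essentially implies $F_j$, and that $F_{j+1}$ essentially implies $E_j$.

\smallskip\noindent
\emph{The ceiling persists.} Given the past at time $s_j$, the probability of $F_j^c$ is a function of $X_{s_j}$ only. We may therefore estimate it with any coupling that we like. On $E_j$, use the order-preserving coupling with the chain started from $Y_{s_j}+jR+1$. It shows that this probability is at most the probability that the chain started from $Y_{s_j}$ visits $\cR^c$ within time $5N^2$. Since $Y_{s_j}$ has law $\pi$,
\begin{equation}\label{eq:ceiling}
\P(E_j\setminus F_j)\le N^{-100}.
\end{equation}

\smallskip\noindent
\emph{The next layer disappears.} Let $4\le j<J$. On $G\cap G'\cap F_{j+1}$, for all $t\in[s_{j+1},s_j]$, the excess $e=(X_t-Y_t-jR)_+$ is at most $3R+1$. Moreover, $e(v)>0$ implies
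\[
X_t(v)-p(v)-R>(j-2)R\ge jR/2 .
\]
By the definition of $G$, there are at most $2V_*/(jR)$ such sites. Lemma \ref{lem:rate}(i) gives $r_t\ge cj/(R^5V_*)$. If $C_1$ is large enough, the integral of $r$ over $[s_{j+1},s_j]$ is then at least $(\log N)^2$. As $V\le1$ at time $s_j$ implies $E_j$, Lemma \ref{lem:extinct} yields
\begin{equation}\label{eq:layer}
\P\big((G\cap G'\cap F_{j+1})\setminus E_j\big)\le N^{-100}.
\end{equation}

\smallskip
Summing \eqref{eq:ceiling} and \eqref{eq:layer} over $j$, we obtain
\[
\P(F_4)\ge\P(G\cap G')-2JN^{-100}=1-o(1).
\]
On $F_4$ we have $X_t\le p+6R$ for all $t\in[N^2,5N^2]$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:merge}}
We couple $X$ with a stationary process $Y$ on the time interval $[N^2,5N^2]$. At time $N^2$ we use \eqref{eq:init}, so that $\E V_{N^2}\le N^2R^{-40}$. We then run the coupling of Section \ref{sec:coupling} until time $3N^2$.

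\smallskip\noindent
\emph{The excess becomes tiny.} Let $\gamma=R^{-20}$. Each of the following statements holds with probability $1-o(1)$.
\begin{itemize}
\item For all $t\in[N^2,5N^2]$, we have $Y_t\in\cR$ and $|X_t-Y_t|\le7R$. This follows from Propositions \ref{prop:rigid} and \ref{prop:flat} and from \eqref{eq:exit}.
\item For all $t\in[N^2,3N^2]$, we have $V_t\le V_*$. This is the maximal inequality.
\item During at least half of the interval $[N^2,2N^2]$, we have $n_\gamma\le N^2R^{-17}$. Indeed, Lemma \ref{lem:small} gives $\E\,n_\gamma\le CN^2R^{-18}$ at each time, and we apply Markov's inequality to the time integral.
\end{itemize}
When all three hold, Lemma \ref{lem:rate}(ii) gives $r_t\ge cR^{11}N^{-2}$ during half of $[N^2,2N^2]$. By Lemma \ref{lem:extinct}, $V_{2N^2}\le N^{-100}$ with probability $1-o(1)$.

\smallskip\noindent
\emph{The excess vanishes.} If $\X=\Z$, the last bound already means that $V_{2N^2}=0$. Let $\X=\R$. By Lemma \ref{lem:small} and \eqref{eq:exit}, with probability $1-o(1)$ we have $g_{Y_t}(v)\ge N^{-20}$ for all $v\in D$ and all $t\in[2N^2,3N^2]$.

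Call an update a \emph{failure} if $e^+>0$. An update at $v$ that is not a failure sets $e(v)$ to zero, so $V$ does not increase before the first failure. By \eqref{eq:fail} and Lemma \ref{lem:coupling}, as long as the two bounds above hold, failures occur at total rate at most
\[
2N^{20}\sum_{v\in D}\bar e(v)\le2N^{-80}.
\]
Hence, with probability $1-o(1)$, there is no failure during $[2N^2,3N^2]$ and every site of $D$ is updated. In all cases we have shown that
\[
\P\big(X_{3N^2}\le Y_{3N^2}\big)=1-o(1).
\]

\smallskip\noindent
\emph{The deficit vanishes.} Let $V'=\sum_{v\in D}(Y(v)-X(v))_+$. Then $V'=V+\vol(Y)-\vol(X)$. Since $V$ is a supermartingale, \eqref{eq:init} and \eqref{eq:t1} give $\E V'_{3N^2}\le2N^2R^{-40}$. During $[3N^2,5N^2]$ we use the mirror coupling, which preserves the relation $X\le Y$. The mirror version of the two previous steps shows that $V'_{5N^2}=0$ with probability $1-o(1)$.

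Thus $X_{5N^2}=Y_{5N^2}$ with probability $1-o(1)$, uniformly in the initial state. This proves Proposition \ref{prop:merge}, and with it Theorems \ref{th:domain} and \ref{th:main}. \qed

\appendix

\section{Rigidity at equilibrium}\label{app}

We prove Proposition \ref{prop:rigid} by comparison with an explicit random array, a strategy used in \cite{CMT12}. The explicit array is an interlacing chain on the circle of the kind studied in \cite{MOW09}.

\subsection*{A Markov chain of columns}
Encode a column $(x_i)$ by $z_i=x_i$ and $M=\ell$ if $\X=\R$, and by $z_i=x_i+i$ and $M=\ell+n$ if $\X=\Z$. Up to null sets, $z_1<\dots<z_n<z_{n+1}=z_1+M$, and the next column $z'$ is constrained by $z_j\le z'_j<z_{j+1}$. Let $dz'$ be Lebesgue or counting measure on this set. Define
\[
W(z):=\prod_{1\le j<j'\le n}\sin\frac{\pi(z_{j'}-z_j)}M>0,\qquad\theta_j:=\frac{2\pi}M\Big(j-\frac{n+1}2\Big)\quad(j\in\Z).
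\]
Then $W(z)$ is a constant multiple of $\det[e^{\mathrm i\theta_jz_{j'}}]_{j,j'\le n}$. We claim that, for real $\tau$,
\begin{equation}\label{eq:eigen}
\int e^{-\tau\sum_j(z'_j-z_j)}\,W(z')\,dz'=\Lambda(\tau)W(z),
\end{equation}
where
\[
\Lambda(\tau)=\frac{1-\omega}{\prod_{j=1}^n\chi(\tau-\mathrm i\theta_j)},\qquad\omega=(-1)^{n-1}e^{-\tau M}.
\]
Here $\chi(s)=s$ if $\X=\R$ and $\chi(s)=1-e^{-s}$ if $\X=\Z$, and $\Lambda$ is extended by continuity at $\tau=0$.

To see this, let $\mathbf c_{j'}$ be the vector $(e^{(\mathrm i\theta_j-\tau)z_{j'}})_{j\le n}$, and integrate each column of the determinant separately. Column $j'$ becomes $\mathbf c_{j'}-\mathbf c_{j'+1}$, with its $j$-th entry divided by $\chi(\tau-\mathrm i\theta_j)$. Since $\mathbf c_{n+1}=\omega\mathbf c_1$, we have $\det[\mathbf c_{j'}-\mathbf c_{j'+1}]=(1-\omega)\det[\mathbf c_{j'}]$. This proves \eqref{eq:eigen}.

By \eqref{eq:eigen}, the formula
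\[
T(z,dz')=e^{-\tau\sum_j(z'_j-z_j)}\frac{W(z')}{\Lambda(\tau)W(z)}\,dz'
\]
defines a Markov kernel. The reflection $z\mapsto-z$ shows that \eqref{eq:eigen} also holds with the integral taken over the earlier column. Hence the law proportional to $W^2$, on $n$-point subsets of the circle $\X/M\Z$, is invariant. Start the chain from this law, labelled so that $0\le z_1<\dots<z_n<M$, and run it for $N$ steps. This gives a random interlacing array $\hat x$. Its density depends only on the columns $0$ and $N$, so it is uniform conditionally on its values off $D$.

\subsection*{Column sums}
Given any $z$, the increment $\sum_j(z'_j-z_j)$ has moment generating function $s\mapsto\Lambda(\tau-s)/\Lambda(\tau)$. So the increments of the column sums $S_k$ of $\hat x$ are i.i.d. Their support has endpoints $0$ and $\ell$, and $0<\alpha n<\ell$. We can therefore choose $\tau$ so that their mean is $\alpha n$.

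The zeros of $1-\omega$ are the points $\tau=\mathrm i\theta_j$, $j\in\Z$. Factorizing $1-\omega$ gives
\begin{align*}
\Lambda(\tau)&=\mathrm{const}\cdot e^{-\tau M/2}\prod_{j>n}\Big(1+\frac{\tau^2}{\theta_j^2}\Big)&&\text{if }\X=\R,\\
\Lambda(\tau)&=\prod_{j=n+1}^{M}\big|1-e^{\mathrm i\theta_j-\tau}\big|&&\text{if }\X=\Z .
\end{align*}
In the first case $\sum_{j>n}\theta_j^{-2}\le CN$. In the second case all the angles $\theta_j$ that appear lie in $[c,2\pi-c]$. In both cases $(\log\Lambda)''\le CN$ on $\R$. The Chernoff bound gives
\begin{equation}\label{eq:sums}
\max_{k\le N}|S_k-S_0-\alpha nk|\le N(\log N)^2
\end{equation}
with probability at least $1-e^{-c(\log N)^2}$.

\subsection*{Spacings within a column}
Each column, viewed on the circle, is a determinantal process with the projection kernel
\[
K(z,z')=\frac1M\sum_{j=1}^ne^{\mathrm i\theta_j(z-z')}.
\]
The number of points in an arc $I$ has mean $n|I|/M$. Its variance is $\int_I\int_{I^c}|K|^2\le C\log N$, because $|K(z,z')|\le C/(1+\mathrm{dist}(z,z'))$. For a determinantal process with a Hermitian kernel of finite rank, the number of points in a given set is distributed as a sum of independent Bernoulli variables \cite[Theorem 7]{HKPV06}.

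Apply Bernstein's inequality, and take a union bound over all columns and all arcs with endpoints on a grid of bounded mesh. With probability at least $1-e^{-c(\log N)^2}$, every arc in every column contains $n|I|/M+O((\log N)^2)$ points. On this event $\hat x(0,1)=O((\log N)^2)$, and
\[
|\hat x(k,j)-\hat x(k,j')-\beta(j-j')|\le C(\log N)^2\qquad\text{for all }k,j,j' .
\]
Average over $j'$ and use \eqref{eq:sums}. We obtain
\begin{equation}\label{eq:hat}
\P\big(\max|\hat x-p|\le C(\log N)^2\big)\ge1-e^{-c(\log N)^2}.
\end{equation}

\subsection*{Comparison with $\pi$}
By averaging, there are boundary values $b$ off $D$ such that \eqref{eq:hat} also holds under the uniform law $\pi^b$ with these boundary values. In particular $p_*\le b+h$ off $D$, for some integer $h\le C(\log N)^2$.

Let $X$ and $Y$ be stationary chains with laws $\pi$ and $\pi^b$, and couple $X$ with $Y+h$ as in Section \ref{sec:coupling}. By Lemma \ref{lem:coupling}, $\E V_t\to0$ as $t\to\infty$. Hence
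\[
\pi\big(\max(x-p)>R\big)\le\pi^b\big(\max(x-p)>R-h-1\big)\le e^{-c(\log N)^2}.
\]
The mirror argument bounds $\min(x-p)$, which proves Proposition \ref{prop:rigid}. \qed

\begin{thebibliography}{HKPV06}

\bibitem[Bou09]{Bou09} \textsc{C.~Boutillier}. The bead model and limit behaviors of dimer models. \emph{Ann. Probab.} \textbf{37} (2009).

\bibitem[Che26]{Che26} \textsc{J.~P. Chen}. Canonical local equilibrium and cutoff profiles for the symmetric exclusion process on discrete tori. arXiv:2609.10304 (2026).

\bibitem[CLL20]{CLL20} \textsc{P.~Caputo}, \textsc{C.~Labb\'e} and \textsc{H.~Lacoin}. Mixing time of the adjacent walk on the simplex. \emph{Ann. Probab.} \textbf{48} (2020). arXiv:1904.01088.

\bibitem[CLL22]{CLL22} \textsc{P.~Caputo}, \textsc{C.~Labb\'e} and \textsc{H.~Lacoin}. Spectral gap and cutoff phenomenon for the Gibbs sampler of $\nabla\varphi$ interfaces with convex potential. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} \textbf{58} (2022).

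\bibitem[CMT12]{CMT12} \textsc{P.~Caputo}, \textsc{F.~Martinelli} and \textsc{F.~L. Toninelli}. Mixing times of monotone surfaces and SOS interfaces: a mean curvature approach. \emph{Comm. Math. Phys.} \textbf{311} (2012).

\bibitem[CW97]{CW97} \textsc{M.-F. Chen} and \textsc{F.-Y. Wang}. Estimation of spectral gap for elliptic operators. \emph{Trans. Amer. Math. Soc.} \textbf{349} (1997).

\bibitem[GG23]{GG23} \textsc{S.~Ganguly} and \textsc{R.~Gheissari}. Cutoff for the Glauber dynamics of the lattice free field. \emph{Probab. Math. Phys.} \textbf{4} (2023).

\bibitem[HKPV06]{HKPV06} \textsc{J.~B. Hough}, \textsc{M.~Krishnapur}, \textsc{Y.~Peres} and \textsc{B.~Vir\'ag}. Determinantal processes and independence. \emph{Probab. Surv.} \textbf{3} (2006).

\bibitem[HKS26]{HKS26} \textsc{J.~Hermon}, \textsc{G.~Kozma} and \textsc{J.~Salez}. Universality of cutoff for the exclusion process. arXiv:2609.31187 (2026).

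\bibitem[KV26]{KV26} \textsc{Y.~Kook} and \textsc{S.~S. Vempala}. Spectral gaps of Hit-and-Run and Coordinate Hit-and-Run. arXiv:2608.16878 (2026).

\bibitem[Lac16]{Lac16} \textsc{H.~Lacoin}. Mixing time and cutoff for the adjacent transposition shuffle and the simple exclusion. \emph{Ann. Probab.} \textbf{44} (2016).

\bibitem[LRS01]{LRS01} \textsc{M.~Luby}, \textsc{D.~Randall} and \textsc{A.~Sinclair}. Markov chain algorithms for planar lattice structures. \emph{SIAM J. Comput.} \textbf{31} (2001).

\bibitem[LT15]{LT15} \textsc{B.~Laslier} and \textsc{F.~L. Toninelli}. Lozenge tilings, Glauber dynamics and macroscopic shape. \emph{Comm. Math. Phys.} \textbf{338} (2015).

\bibitem[LT18]{LT18} \textsc{B.~Laslier} and \textsc{F.~L. Toninelli}. Lozenge tiling dynamics and convergence to the hydrodynamic equation. \emph{Comm. Math. Phys.} \textbf{358} (2018).

\bibitem[MOW09]{MOW09} \textsc{A.~P. Metcalfe}, \textsc{N.~O'Connell} and \textsc{J.~Warren}. Interlaced processes on the circle. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} \textbf{45} (2009).

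\bibitem[Wil04]{Wil04} \textsc{D.~B. Wilson}. Mixing times of lozenge tiling and card shuffling Markov chains. \emph{Ann. Appl. Probab.} \textbf{14} (2004).

\end{thebibliography}

\end{document}
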